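# The quasi-isometric classification of right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all right-angled Artin groups up to quasi-isometry. After an elementary normalization of the defining graphs, two such groups are quasi-isometric if and only if their graphs cover a common finite weighted graph. This criterion can be checked by an algorithm.

## 1. Introduction

The right-angled Artin group $A_\Gamma$ is generated by the vertices of a finite graph $\Gamma$, with adjacent vertices commuting. The quasi-isometric classification of these groups is a long-standing problem, so far solved only in special cases (see [BGT] for a recent account). The main known cases are:

- trees (Behrstock–Neumann [BN]) and $n$-trees (Behrstock–Januszkiewicz–Neumann [BJN]), where the invariant is a bisimilarity class;
- atomic graphs (Bestvina–Kleiner–Sageev [BKS]);
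- groups with finite outer automorphism group, and groups of "weak type I" or "type II" (Huang [H1, H2]), where quasi-isometry implies commensurability;
- many groups that split over $\mathbb Z$ (Margolis [M]), where stretch factors appear.

We solve the problem with no hypothesis on the graphs.

### Definitions

Graphs are simple and nonempty. A set of vertices is identified with the subgraph it induces. We write $S^\perp$ for the set of vertices adjacent to all of $S$, and $\partial S$ for the set of vertices outside $S$ with a neighbour in $S$. For a positive function $\mu$ and a finite set $Q$, put $\mu(Q)=\prod_{x\in Q}\mu(x)$.

A *branch at $t$* in a graph $Y$ is a component of $Y-\operatorname{st}(t)$. Branches with the same boundary are *siblings*, and a class $F$ of siblings is a *family*. Its *base* is $(\partial F)^\perp$. Each $B\in F$ is a branch at every vertex of the base outside $B$.

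A family is *flat* if its base is a clique. It is *splitting* if its base meets at least two components of $Y-\partial F$, and then all components meeting the base belong to $F$. The base of a non-splitting family misses all its members. A *free vertex* is a branch with one vertex. A finite graph is *normal* if each splitting family contains exactly two free vertices.

The *extension graph* $M^e$ of a finite graph $M$ [KK] has as vertices the conjugates in $A_M$ of the vertices of $M$, with distinct commuting elements adjacent. It has an evident *type* map $\operatorname{tp}:M^e\to M$. A *section* is a subgraph $C$ mapped isomorphically onto $M$, and $C(S)$ denotes its part over $S\subset M$.

If $K$ is a branch of $M$ at $v$, let $B_C(K)$ be the branch of $M^e$ at $C(v)$ containing $C(K)$. Put $B(K)=B_M(K)$. By Lemma 2.1, every branch of $M^e$ is a conjugate of $B(K)$ for a unique $K$, called its *type*. Siblings of the same type are *twins*.

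Let $\Delta\subset M^e$ be finite. A *$\Delta$-branch* is a branch of $M^e$ at a vertex of $\Delta$ that meets $\Delta$. We call $\Delta$ *convex* if every $\Delta$-branch $B$ satisfies:

- **(C1)** $B\cap\Delta$ is connected, and each vertex of $\partial B\cap\Delta$ has a neighbour in it.
- **(C2)** Each vertex of $\Delta$ adjacent to all of $\partial B\cap\Delta$ is adjacent to all of $\partial B$.

Then $B\mapsto B\cap\Delta$ is a bijection from the $\Delta$-branches to the branches of the graph $\Delta$. Denote its inverse by $K\mapsto\tilde K$. We call $\Delta$ *admissible* if it is convex, contains a section, and has the following lifting property.

- **(L)** If $C\subset\Delta$ is a section and $B$ is a twin of $B_C(K)$ meeting $\Delta$, then some section $C'\subset\Delta$ agrees with $C$ outside $K$ and has $C'(K)\subset B$.

A *weighted graph* $(M,w)$ is a finite graph with a positive real function $w$ on its branches. A finite graph $\Gamma$ *covers* $(M,w)$ if it can be identified with an admissible subgraph of $M^e$ so that, for some $\mu:\Gamma\to\mathbb R_{>0}$,
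$$n(K)=w(\operatorname{tp}\tilde K)\,\mu(Q)\tag{1}$$
for every branch $K$ of $\Gamma$ in a flat family with base $Q$. Here $n(K)$ counts the siblings $K'$ of $K$, including $K$, for which $\tilde K'$ is a twin of $\tilde K$.

### The result

**Main Theorem.**

1. *From any finite graph one can compute a normal graph defining a quasi-isometric group.*
2. *If $\Gamma$ and $\Lambda$ are normal, then $A_\Gamma$ and $A_\Lambda$ are quasi-isometric if and only if $\Gamma$ and $\Lambda$ cover a common weighted graph.*
3. *There is an algorithm that decides, for arbitrary finite graphs $\Gamma$ and $\Lambda$, whether $A_\Gamma$ and $A_\Lambda$ are quasi-isometric.*

For example, a tree of diameter at least 3 is normalized by giving each internal vertex exactly two leaves. It then covers the normal tree with two internal vertices, which recovers the theorem of [BN]. The weights record ratios, such as $m:n$ for a graph made of $m$ pentagons and $n$ hexagons glued along a vertex star.

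Sections 2 and 4 develop the combinatorics, and Section 3 proves part 1. Section 5 turns a quasi-isometry into an isomorphism of extension graphs with stretch factors. Section 6 extracts a common finite quotient, Section 7 proves the converse, and Section 8 gives the algorithm.

The one deep external input is a theorem of Huang, stated in Section 5. We also build on several earlier ideas: bisimilarity [BN, BJN], doubling in extension graphs [KK], permuting and counting branches [H1, H2], stretch factors [CM, M], and the flexibility of non-amenable groups and free products [W, PW].

## 2. Extension graphs

Let $X=\Gamma^e$ and $A=A_\Gamma$, acting by conjugation. For $S\subset\Gamma$ put $S^e=A_S\cdot S$. The set $gS^e$ is called *parabolic*, and *standard at $g$*. It is the parabolic set of the *standard coset* $gA_S$.

We use these standard facts (see [S, KK, H1]). We have $(S^e)^\perp=(S^\perp)^e$ and $S^e\cap T^e=(S\cap T)^e$. The stabilizer of $S^e$ is $A_{S\cup S^\perp}$. Intersections of parabolic sets are parabolic, and a proper parabolic subset has fewer types.

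**Coordinates.** The edge $(g,gv)$ of the Cayley graph has *direction* $gvg^{-1}\in X$. For $t\in X$, let $t(g)$ be the signed number of edges of direction $t$ on a path from $1$ to $g$. The Cayley graph is the 1-skeleton of a CAT(0) cube complex, whose hyperplanes are the half-integer levels of these coordinates. Thus $d(g,h)=\sum_t|t(g)-t(h)|$. Write $d_V$ for the partial sum over $t\in V$.

On $gA_S$, the coordinates outside $gS^e$ are constant and the others take every value. The set $P_x=\{g:x\in g\Gamma\}$ is a standard coset with parabolic set $\operatorname{st}(x)$. For $t\notin\operatorname{st}(x)$, let $t(x)$ be the value of $t$ on $P_x$. If $x,y$ are adjacent then $P_x$ meets $P_y$. Hence $t(x)$ depends only on the branch $B$ at $t$ containing $x$, and we also write it $t(B)$. Counting separating hyperplanes gives
$$d_V(g,P_x)=\sum_{t\in V-\operatorname{st}(x)}|t(g)-t(x)|,\qquad d_V(P_x,P_y)=\sum_{t\in V-\operatorname{st}(x)-\operatorname{st}(y)}|t(x)-t(y)|.\tag{2}$$

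**The tree $T_D$.** Fix $D\subsetneq\Gamma$. Call the cosets $gA_{D\cup D^\perp}$ *hubs*. Call the cosets $gA_{K\cup D}$, for components $K$ of $\Gamma-D$, *blocks*. Joining each hub to the blocks it meets gives a bipartite Bass–Serre tree $T_D$. These hubs and blocks *carry* the sets $gD^e$ and $g(K\cup D)^e$ respectively.

Every edge of $X$ is carried by a block. Since $P_x$ is connected, the hubs and blocks carrying $x$ form a subtree. If $\operatorname{tp}x\notin D$, this subtree is one block, which carries all of $\operatorname{st}(x)$. It follows that each component of $X-D^e$ lies in a single direction at the hub $A_{D\cup D^\perp}$.

We call the branch $gB(K)$ *standard at $g$*.

**Lemma 2.1.**

(a) Let $K$ be a branch of $\Gamma$ with boundary $D$ and base $U$. Then $\partial B(K)=D^e$, $B(K)\cap\Gamma=K$ and $B(K)\cap U^e=(U\cap K)^e$. The stabilizer of $B(K)$ is $A_D\times A_{U\cap K}$.

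(b) For $t\in X$, the branches at $t$ that meet $\Gamma$ are standard at $1$, with at most one exception. If $t\in S^e$, an exceptional branch meets $S$.

(c) Every branch is $gB(K)$ for a unique $K$. The siblings of $B(K)$ are the $uB(K')$ with $u\in A_U$ and $K'$ a sibling of $K$.

(d) Every branch has connected or empty intersection with $\Gamma$. Two distinct siblings meeting $\Gamma$ are both standard at $1$, and so are not twins.

In particular, twin classes are infinite and $\Gamma$ is admissible in $X$.

*Proof.* (a) Let $K$ be a branch at $v$. By the description of $T_D$, the component of $X-D^e$ containing $K$ misses $v$ and the rest of $\Gamma$. Since $D^e\subset\operatorname{lk}(v)$, this component is $B(K)$. Each generator in $D\cup(U\cap K)$ preserves $D^e$ and fixes a vertex of $K$, so it preserves $B(K)$. Hence $\partial B(K)=D^e$. Elements of $A_U-A_{U\cap K}$ change the direction at the hub. Since $A_U$ is the free product of the groups $A_{U\cap K'}$ over the components $K'$ of $\Gamma-D$, the other assertions follow.

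(b) We may assume $t\notin\Gamma$. Let $s\in\Gamma$ be the direction of the first edge of a shortest path from $1$ to $P_t$. Then $s\notin\operatorname{st}(t)$ and $s(t)\ne0$. If $t\in S^e$, this forces $s\in S$. Since $s(u)=0$ for $u\in\Gamma-\operatorname{st}(s)$, it also forces $\Gamma\cap\operatorname{st}(t)\subset\operatorname{lk}(s)$.

So a component $K$ of $\Gamma-\operatorname{st}(t)$ not containing $s$ is a branch of $\Gamma$ at $s$. We have $\partial B(K)\subset\operatorname{lk}(t)$, and $t\notin B(K)$ because $s(t)\neq0$. Thus $B(K)$ is a branch at $t$. This proves (b) and the first assertion of (d).

(c) Given a branch $B$ at $t$, choose $g$ closest to $P_t$ such that $g\Gamma$ meets $B$, and translate $g$ to $1$. If $B$ were exceptional it would contain $s$, and we could move closer to $P_t$. So $B$ is standard. The rest follows from (a) and the description of $T_D$.

(d) Any two siblings are branches at a common vertex, since the base meets either no member of the family or infinitely many. By (b), one of the two is standard at $1$, say with boundary $D^e$. The other is $uB(K')$. It can meet $\Gamma$ only if its direction in $T_D$ is a block containing $1$, and then it equals $B(K')$. ∎

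A *swap* is an involutive automorphism $\sigma$ of $X$ that exchanges two distinct siblings $B,B'$ and fixes all other vertices. Its *fold*, with *source* $B$ and *target* $B'$, is the graph homomorphism equal to $\sigma$ on $B$ and to the identity elsewhere.

Distinct twins satisfy $B'=uB$ with $u$ in the group generated by the base. They are exchanged by the *translation swap* that equals $u$ on $B$ and $u^{-1}$ on $B'$.

**Lemma 2.2.** If an automorphism $\sigma$ agrees with $a\in A$ on $\operatorname{st}(z)$, then $\sigma B=aB$ for every branch $B$ with $z\in\partial B$. A translation swap in a family $F$ acts on each other family as some element of $A$ does.

*Proof.* Such a $B$ is the branch at $t$ containing $y$, for some $t,y\in\operatorname{lk}(z)$. This proves the first claim. It implies the second for every family whose boundary contains some $z\notin\partial F$. If instead the boundary is $E\subsetneq\partial F$, then the swap is supported in one component of $X-E$, so it preserves every component. ∎

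An *elementary fold* takes a branch $B$ at a vertex $s\in\Gamma$ with $s(B)\neq0$, and translates it by $s^{\pm1}$ so as to decrease $|s(B)|$. Its source misses $\Gamma$, and it decreases $d(1,P_x)$ for all $x\in B$. Every $x\notin\Gamma$ lies in such a source. So *every finite set can be carried into $\Gamma$ by elementary folds.*

**Lemma 2.3.** Let $\emptyset\ne Z\subset B(K)$. Suppose that every vertex of $\Gamma$ adjacent to all of $\partial Z\cap\partial K$ is adjacent to all of $\partial K$. Then the image of $Z$ under any elementary fold meets $B(K)$.

*Proof.* Let the fold be at $s$, and let $U$ be the base of $K$. If $s\in\partial K\cup(U\cap K)$, then $s$ preserves $B(K)$. If $s\in U-K$, then $B(K)$ is a branch at $s$ with coordinate $0$, so it is fixed. Otherwise some vertex of $\partial Z\cap\partial K$ lies outside $\operatorname{st}(s)$, and its neighbours in $Z$ are not in the source. ∎

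**Lemma 2.4.** Let $C$ be a section agreeing with $\Gamma$ outside $E\subset\Gamma$. Then $C=\tau_1\cdots\tau_n\Gamma$, where each $\tau_i$ is a translation swap and the set $K_i$ of vertices of $\Gamma$ moved by $\tau_i$ is empty or a branch contained in $E$. If $E$ is a branch and $C(E)\subset B(E)$, then $K_i\neq E$ for all $i$.

*Proof.* Carry $C$ into $\Gamma$ by elementary folds, through sections $C=C_0,\dots,C_n=\Gamma$. Let the $i$-th fold have swap $\tau_i$, target $B_i$, and source meeting $C_{i-1}$.

Suppose, by descending induction, that $C_i$ is the image of $\Gamma$ under an automorphism. Then $C_i\cap B_i$ is connected by Lemma 2.1(d). If $C_{i-1}$ met $B_i$, this intersection would consist of two nonempty sets whose types are disjoint and non-adjacent. So $C_{i-1}$ misses $B_i$, and $C_{i-1}=\tau_iC_i$.

Now $K_i=\Gamma\cap B_i$, which lies in $E$ because $\Gamma-E\subset C_{i-1}$. Under the last hypothesis, Lemma 2.3 shows inductively that every $C_i(E)$ lies in $B(E)$. Hence $B_i\ne B(E)$. ∎

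Thus the group $H=H(X)$ of automorphisms preserving vertex types is transitive on sections. It also preserves the types of branches. Indeed, for $h\in H$ and $g\in A$, the map $hg$ agrees on $\Gamma$ with a product of translation swaps, and these preserve branch types by Lemma 2.2.

## 3. Normalization

**Lemma 3.1.** Let $D$ be the boundary of a splitting family of $\Gamma$. Let $\Gamma^+$ be obtained by adding a vertex $v$ with link $D$. Then $A_{\Gamma^+}$ is quasi-isometric to $A_\Gamma$.

*Proof.* This is a relative version of an argument in [PW]. Write $\Gamma=\Gamma_1\cup_D\Gamma_2$ with both sets $U_i=\Gamma_i\cap D^\perp$ nonempty. Let $Y_k$ be the tree of spaces built from Cayley graphs of $A_{\Gamma_1}$ and $A_{\Gamma_2}$ in which every $A_D$-coset is joined, by $k$ label-preserving cylinders, to Cayley graphs of the other kind. This description determines $Y_k$ up to isometry. The space $Y_1$ is quasi-isometric to $A_\Gamma$, and $Y_2$ to $A_{\Gamma^+}$.

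The cylinders of $Y_2$ are partitioned among subspaces $A_D\times R$. Here $R$ is a tree of pieces $A_{U_1}$ and $A_{U_2}$, with two connecting edges at each point. Choose a root point in $R$. Each piece then has an entry point, and two children are attached at each of its other points.

At every non-entry point, keep the first child $c$. Let $c'$ be the first child at a chosen neighbour of the entry point of $c$, and reattach the second child to the entry point of $c'$. This respects the two kinds of pieces. Now non-entry points have one child, and entry points have one or two. In each piece, shift the children by at most two steps along a geodesic ray from the entry point, so that every point has exactly one connecting edge.

All these moves are uniformly bounded, as are their inverses. Performing them in every $A_D\times R$ turns $Y_2$ into $Y_1$. ∎

*Proof of part 1.* First delete free vertices until no family has more than two. Then repeatedly add a free vertex to a splitting family that has fewer than two. By Lemma 3.1, it remains to show that this stops.

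Choose $a,b\in D^\perp$ in different components of $\Gamma-D$, so that $\operatorname{lk}(v)=\operatorname{lk}(a)\cap\operatorname{lk}(b)$. An intersection of links in $\Gamma^+$ contains $v$ exactly when it contains $a$ and $b$. So it is determined by its trace on $\Gamma$.

Let $E\neq D$ be the boundary of a splitting family of $\Gamma^+$. It is an intersection of two links. If $v\in E^\perp$, then $E\subsetneq D$, and $a\in E^\perp$ lies in the same component of $\Gamma^+-E$ as $v$. So in all cases $E-v$ is the boundary of a splitting family of $\Gamma$. By the previous paragraph, that family determines $E$ and has the same free vertices. Hence the total number of missing free vertices decreases. ∎

## 4. Convex subgraphs

Let $\sigma$ be a swap of $B_0$ and $B_1$, both branches at $t_0$, and put $E=\partial B_0$. Each vertex of $E$ is adjacent to $t_0$ and has neighbours in $B_0$ and $B_1$. So any branch $B$ at a vertex $t$ falls into one of three cases.

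- **(T1)** $B$ misses $E$. Then $B\subset B_0$, or $B\subset B_1$, or $B\cup\partial B$ misses both.
- **(T2)** $B$ meets $E$ and $t\in E$. Then $\sigma B=B$ and $t_0\in\partial B$.
- **(T3)** $B$ meets $E$ and $t\notin E$. Then $B$ contains each $B_i$ that does not contain $t$.

In the next two lemmas, $\Delta$ is convex, contains $t_0$, and meets $B_0$.

**Lemma 4.1 (duplication).** Suppose $B_1$ misses $\Delta$, and put $\Delta^+=\Delta\cup\sigma\Delta$.

(a) $\Delta^+$ is convex. Every $\Delta^+$-branch is a $\Delta$-branch or the $\sigma$-image of one.

(b) A sibling of a $\Delta$-branch that meets $\Delta^+$ but not $\Delta$ equals $B_1$.

(c) If $\Delta$ is admissible and $\sigma\in H$, then $\Delta^+$ is admissible.

As a graph, $\Delta^+$ is $\Delta$ with a second copy of the branch $B_0\cap\Delta$ attached along the same boundary.

*Proof.* (a) Let $B$ be a $\Delta^+$-branch at $t$. By symmetry assume $t\in\Delta$.

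Suppose $t\notin E$, so that $\partial B$ misses $B_1$. If $t$ is adjacent to all of $E\cap\Delta$, then $B_1$ is a branch at $t$ by (C2). Otherwise $B_1$ lies in the same branch at $t$ as some vertex of $E\cap\Delta$, and this vertex has a neighbour in the connected set $B_1\cap\Delta^+$. Either way, $B$ is $B_1$ or a $\Delta$-branch, and (C1) holds.

Suppose $t\in E$. By symmetry assume that $B$ meets $\Delta$. In case (T1), nothing is added to $B\cap\Delta$ or $\partial B\cap\Delta$. In case (T2), $t_0$ has a neighbour in $B\cap\Delta$, and $\sigma$ fixes it. So $(B\cap\Delta)\cup\sigma(B\cap\Delta)$ is connected, and (C1) follows.

For (C2), we may assume that $B$ is a $\Delta$-branch and that the vertex $s$ adjacent to $\partial B\cap\Delta^+$ lies in $B_1$. Then $\partial B\cap\Delta\subset E$. So $t_0$ and $\sigma s$ are adjacent to all of $\partial B\cap\Delta$, and hence to all of $\partial B$. Therefore $\partial B\subset E$, and $s$ is adjacent to all of $\partial B$.

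(b) Let $B'$ be such a sibling of the $\Delta$-branch $B$. It is a $\Delta^+$-branch, and the proof of (a) shows that $B'\subset B_1$. Then $\partial B\cap\Delta\subset E\subset\operatorname{lk}(t_0)$. By (C2), $\partial B'=\partial B$ lies in $\operatorname{lk}(t_0)$ and so misses $B_1$. Hence $B'=B_1$.

(c) A section $C\subset\Delta^+$ misses one of the twins $B_0,B_1$, so by symmetry assume $C\subset\Delta$. By (b), the only new instance of (L) concerns $B_1$. Apply $\sigma$ to the section that (L) provides for $B_0$. ∎

**Lemma 4.2 (deletion).** If $\sigma(\Delta\cap B_1)\subset\Delta$, then $\Delta^-=\Delta-B_1$ is convex.

*Proof.* Let $B$ be a $\Delta^-$-branch at $t$. In case (T1), nothing is removed from $B\cap\Delta$ or $\partial B\cap\Delta$.

In case (T3), $\partial B$ misses $B_1$. Put $R=\Delta\cap B_0$ if $t\notin B_0$, and $R=\{t_0\}$ otherwise. Then $R\subset B\cap\Delta^-$ is connected and contains a neighbour of each vertex of $E\cap\Delta$. So $R$ can replace $\Delta\cap B_1$ in verifying (C1), while (C2) is unchanged.

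In case (T2), the fold with source $B_1$ maps $B\cap\Delta$ and $\partial B\cap\Delta$ onto their traces on $\Delta^-$. This gives (C1). For (C2), we may assume that $\partial B\cap\Delta$ meets $B_1$. Then $\partial B\cap\Delta^-$ contains $t_0$ and a vertex of $B_0$. A vertex adjacent to all of this set lies in $E$ and is fixed by $\sigma$. So it is adjacent to all of $\partial B\cap\Delta$. ∎

**Proposition 4.3.** If $\Delta\subset M^e$ is admissible, the inclusion extends to an isomorphism $\alpha:\Delta^e\to M^e$ with $\alpha A_\Delta\alpha^{-1}\subset H(M^e)$.

*Proof.* We first show that any vertex can be reached from $\Delta$ by finitely many duplications along translation swaps. Build a sequence $\Delta=\Delta_0\subset\Delta_1\subset\cdots$ of such duplications, so that every twin of every $\Delta_i$-branch meets the union $Y$.

We claim that if sections $C\subset Y$ and $C'$ agree outside a set $K\subset M$, then $C'\subset Y$. The case $K=M$ gives $Y=M^e$.

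We use induction on $|K|$. Write $C=hM$ with $h\in H$, and apply Lemma 2.4 to $h^{-1}C'$. The sections $h\tau_1\cdots\tau_iM$ lead from $C$ to $C'$, and consecutive ones agree outside $K_i$. So we may assume that $K$ is a branch.

The boundaries of $B_C(K)$ and $B_{C'}(K)$ are parabolic sets of type $\partial K$ containing $C(\partial K)$, so they are equal. Thus these branches are twins. By (L) and the choice of $Y$, we may replace $C$ so that they coincide. The last sentence of Lemma 2.4 now reduces the claim to smaller sets.

The same argument applies to admissible subgraphs of $\Delta^e$, so we can go back and forth. Suppose we have an isomorphism between admissible subgraphs of $\Delta^e$ and $M^e$ that extends the identity of $\Delta$. A duplication on one side can be matched by duplicating the corresponding branch on the other. We can therefore include any vertex on either side. The limit $\alpha$ commutes with the maps $\Delta^e\to\Delta\to M$ and $M^e\to M$, which gives the last assertion. ∎

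## 5. From quasi-isometries to similarities

From now on $\Gamma$ and $\Lambda$ are normal, $X=\Gamma^e$ and $X'=\Lambda^e$. In each splitting family of $\Gamma$ or $\Lambda$, colour one free vertex red and the other blue. Colour the free vertices of $X$ and $X'$ by their types.

Let $F$ be a flat family with base $Q$. The *position* of $B\in F$ is $(t(B))_{t\in Q}$. Position identifies each twin class in $F$ with $\mathbb Z^Q$, and gives $F$ a pseudometric. Let $m(F)$ be the number of twin classes in $F$.

**Definition.** A *similarity* $(\varphi,\lambda)$ consists of a colour-preserving isomorphism $\varphi:X\to X'$ and a function $\lambda:X\to\mathbb R_{>0}$ with the following property. For each flat family $F$ with base $Q$, the bijection $F\to\varphi F$ is a quasi-isometry, and $m(F)=\lambda(Q)\,m(\varphi F)$.

No uniformity is required. Similarities can be composed and inverted, with $\lambda$ obeying the chain rule.

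Call $S\subset\Gamma$ *stable* if every quasi-isometry from $A_\Gamma$ to a right-angled Artin group sends each coset of $A_S$ within bounded Hausdorff distance of a standard coset. The bound may depend only on the groups and the quasi-isometry constants.

**Theorem (Huang [H1, §3.2]).** For any finite graph and any vertex $v$, the smallest stable set containing $v$ is $S(v)=\{u:\operatorname{lk}(v)\subset\operatorname{st}(u)\}$.

**Proposition 5.1.** If $A_\Gamma$ and $A_\Lambda$ are quasi-isometric, there is a similarity $X\to X'$.

*Proof.* Let $f$ be a quasi-isometry, with coarse inverse $\bar f$.

*Step 1: stable sets.* Call $gS^e$ stable if $S$ is. For $x\in X$, the smallest stable set containing $x$ is $S(x)=\{y:\operatorname{lk}(x)\subset\operatorname{st}(y)\}$.

Coarse inclusions and coarse intersections of standard cosets correspond to inclusions and intersections of their parabolic sets. The image of a stable coset is stable, by composing quasi-isometries. So $f$ induces a bijection $f_*$ of stable sets. It preserves inclusions, intersections, and cliques with their sizes.

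It also preserves the relation $T\subset S\cup S^\perp$. This is because the union of all standard cosets with parabolic set $S$ is a standard coset with parabolic set $S\cup S^\perp$. Now $S$ and $T$ commute elementwise exactly when $T\subset S\cup S^\perp$, $S\subset T\cup T^\perp$, and $S\cap T$ is a clique. So $f_*$ preserves commutation.

If $y$ commutes with a stable set $T$, then so does $S(y)$. Indeed $S(y)$ commutes with $T-\{y\}$, and if $y\in T$ then $S(y)\subset T$ commutes with $y$. It follows that distinct vertices $x,y$ are adjacent if and only if $S(x)$ and $S(y)$ commute.

*Step 2: the isomorphism.* Define the *class* of $x$ to be $\{y:S(y)=S(x)\}$. If $x$ is not free, then $S(x)$ is a clique. By induction on stable cliques, $f_*$ matches the classes of non-free vertices and preserves their sizes.

Let $x$ be free, with link $D$, and put $S=S(x)$. Write $Z(\cdot)$ for the set of vertices commuting with a given set. Then $S=Z(D)$ and $Z(S)=D$. The class of $x$ consists of the free vertices with link $D$, infinitely many of each colour.

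Put $S'=f_*S$ and $D'=Z(S')$. By Step 1, $Z(S)$ is the union of the stable sets commuting with $S$, and $Z(Z(S))$ is the union of the stable sets commuting with all of those. Hence $Z(D')=S'$. We claim that $D'$ is the boundary of a splitting family. By normality, it then follows that $S'=S(x')$ for a free vertex $x'$.

Consider the stable sets that do not commute with $S$, and join two of them if they commute, allowing loops. Call such a set *active* if it lies on an edge. If $T$ and $T_1$ are joined, then $(T\cup T_1)-D$ is connected. So active sets linked by a path determine the same component of $X-D$. The map $f_*$ identifies this graph with the analogous graph for $S'$.

Suppose the claim fails. Then $S'-D'=(D')^\perp$, which has at least two vertices, lies in one component $W$ of $X'-D'$. The sets $S(y)$ with $y\in W$ are active and linked. Any active $T'\subset S'$ contains one of them and shares a neighbour with it. So active subsets of $S'$ exist and are all linked, and the same holds for $S$.

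But an active $T\subset S$ determines a branch with boundary $D$. Some element of $\langle D^\perp\rangle$ moves this branch while preserving $S$ and $D$. This contradiction proves the claim.

Thus $f_*$ matches all classes. Choose colour-preserving bijections between matched classes. They define an isomorphism $\varphi$ with $S(\varphi x)=f_*S(x)$.

*Step 3: positions.* Let $g\in P_x$. The image of $gA_{S(\operatorname{tp}x)}$ is uniformly close to a standard coset with parabolic set $S(\varphi x)$. This gives the following statement, and its analogue for $\bar f$.

$(*)$ If $t\notin S(x)$, then $(\varphi t)\circ f$ is constant on $gA_{S(\operatorname{tp}x)}$ up to uniformly bounded error. If also $t\notin\operatorname{st}(x)$, the constant is $(\varphi t)(\varphi x)$.

Let $B=gB(K)$ lie in a flat family $F$ with base $Q$, and take $x\in gK$. No $t\in Q$ lies in $\operatorname{st}(x)$. Nor does it lie in $S(x)$, since otherwise $B=\{x\}$ and $F$ would be splitting. So the position of $\varphi B$ is given by the $\varphi Q$-coordinates of $f(g)$, up to bounded error. The same holds for $\bar f$. Hence $F\to\varphi F$ is a quasi-isometry.

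*Step 4: stretch factors.* Let $c$ be the class of a non-free vertex $x$. Identify a standard coset with parabolic set $\varphi c$ with $\mathbb Z^{\varphi c}$. Let $h_c:\mathbb Z^{\varphi c}\to\mathbb Z^c$ be $\bar f$ followed by the $c$-coordinates. Changing the coset changes $h_c$ by a bounded amount.

By $(*)$, motion in the directions of $S(\varphi x)-\varphi c$ affects these coordinates only boundedly, and likewise for $f$. So the analogous map defined by $f$ is a coarse inverse, and $h_c$ is a quasi-isometry. Fix a nonprincipal ultrafilter $\omega$, and put $I_c(n)=[-n,n]^c\cap\mathbb Z^c$. Define $\lambda$ to be constant on $c$, with
$$\lambda(c)=\lim_\omega\frac{|h_c^{-1}I_c(n)|}{|I_c(n)|}\in(0,\infty).$$
Put $\lambda=1$ on free vertices.

The base $Q$ of a flat family $F$ contains no free vertex. If it contains $x$, it contains every vertex with the same star. So it is a union of classes $c_1,\dots,c_k$. Order them so that $c_j$ misses $S(x)$ whenever $x\in c_i$ and $i>j$. If $\varphi B$ has position $(y_1,\dots,y_k)$, then by Step 3 the $c_j$-part of the position of $B$ is
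$$h_{c_j}(y_j)+O(1+|y_1|+\dots+|y_{j-1}|).$$

Let $1=n_0\le n_1\le\dots\le n_k$. The number of $B\in F$ with position in $\prod_j I_{c_j}(n_j)$ is $m(F)\prod_j|I_{c_j}(n_j)|$. For some constant $C$, it also lies between the two numbers
$$m(\varphi F)\prod_j\big|h_{c_j}^{-1}I_{c_j}(n_j\pm Cn_{j-1})\big|.$$
Divide by $\prod_j|I_{c_j}(n_j)|$ and take $\omega$-limits in $n_k$, then in $n_{k-1}$, and so on. This gives $m(F)=\lambda(Q)m(\varphi F)$. ∎

## 6. From similarities to covers

**Proposition 6.1.** If there is a similarity $X\to X'$, then $\Gamma$ and $\Lambda$ cover a common weighted graph.

*Proof.* Let $G$ be the group of automorphisms of $X$ that underlie similarities. Call a swap $\sigma$, and its folds, *good* if $(\sigma,\lambda)$ is a similarity for some $\lambda$ equal to $1$ outside the two swapped branches. Translation swaps are good, by Lemma 2.2.

Write $B\approx B'$ if the two branches are equal or are exchanged by a good swap. Conjugation by similarities preserves good swaps. So $\approx$ is an equivalence relation, and similarities preserve it.

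For $B$ in a flat family $F$, let $m(B)$ be the number of twin classes in its $\approx$-class. This $\approx$-class has density $m(B)/m(F)$ along every Følner sequence of $F$. Bijective quasi-isometries preserve Følner sequences. So every similarity satisfies
$$m(B)=\lambda(Q)\,m(\varphi B),\tag{3}$$
where $Q$ is the base of $F$.

Call a subset of $X$ *reduced* if it meets at most one branch in each $\approx$-class. On a reduced set, a good fold agrees either with its swap or with the identity. Call $\Delta$ a *retract* if every finite subset of $X$ can be carried into $\Delta$ by good folds whose sources miss $\Delta$. Then $\Gamma$ is a convex retract.

*Step 1: reduction.* Let $\Delta\subset\Gamma$ be a convex retract that is not reduced. By Lemma 2.1(d), only finitely many branches both meet $\Delta$ and are equivalent to another branch meeting $\Delta$. Choose such a branch $B_1$, minimal under inclusion. Let $\sigma$ be a good swap of $B_1$ with a branch $B_0$ meeting $\Delta$, and put $E=\partial B_1$. Note that case (T3) cannot occur for a branch that misses $\Delta$ or misses $\sigma\Delta$.

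*We can choose $\sigma$ so that $Z=\sigma(B_1\cap\Delta)$ lies in $\Delta$.* Consider a good fold whose source $L$ misses $\Delta$ and meets $Z$. Let $L'$ be its target and $\tau$ its swap.

If $L$ met $E$, then $\sigma L=L$ by (T2), and $L$ would meet $\Delta$. So $L\subsetneq B_0$. Then $L'$ misses $\sigma\Delta$, since otherwise $\sigma L\subsetneq B_1$ would contradict minimality. If $L'$ met $E$, then (T2) would put a vertex of $E^\perp-B_0$ in $\partial L'=\partial L\subset B_0\cup E$, which is impossible. Since $\partial L'$ meets $B_0$, we conclude that $L'\subset B_0$.

Hence $\tau\sigma\tau$ is a good swap of $B_0$ and $B_1$, and it sends $B_1\cap\Delta$ to the folded image of $Z$. Iterating along a sequence of folds that carries $Z$ into $\Delta$ proves the claim.

*Both $B_0$ and $B_1$ are branches at a vertex of $\Delta$.* Take $t_0\in E^\perp$, choosing a free vertex with link $E$ if the family is splitting. Fold $t_0$ into $\Delta$. If a source containing $t_0$ is a branch at $t$, then $t\notin E$, so the source is in case (T1). Its boundary therefore contains $E$, and the swap fixes $E$ pointwise. So the final vertex has the properties for which $t_0$ was chosen.

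In the non-splitting case, this vertex lies in no member of the family. In the splitting case, it is itself a member. It is not $B_0$ or $B_1$, because the two free vertices of $\Gamma$ with link $E$ have different colours. This proves the claim.

By Lemma 4.2, $\Delta-B_1$ is convex. It is a retract, by appending the fold with source $B_1$. Repeating the process gives convex retracts
$$\Gamma=\Gamma_n\supset\dots\supset\Gamma_0=M$$
with $M$ reduced and $n\le|\Gamma|$.

*Step 2: embedding $\Gamma$ in $M^e$.* We construct duplications along good swaps, $M=M_0\subset\dots\subset M_n=N$, with $\Gamma_i\subset M_i$.

Suppose $M_i$ is given and $\Gamma_i=\Gamma_{i+1}-B_1$ as above. If $B_1$ meets $M_i$, apply to the whole chain a translation swap of $B_1$ with a twin missing $M_i$. This swap fixes $\Gamma_i$. So we may assume that $B_1$ misses $M_i$, and we put $M_{i+1}=M_i\cup\sigma M_i$.

Perform the same abstract duplications in $M^e$, using translation swaps. By Lemma 4.1, $N$ is then a convex subgraph of both $X$ and $M^e$, and it is admissible in $M^e$. Let $B\mapsto B^*$ match the $N$-branches of $X$ and $M^e$ that have the same trace on $N$. Then $\partial B\cap N=\partial B^*\cap N$. Since $\Gamma$ is convex in $X$, it follows directly that $\Gamma$ is convex in $M^e$.

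*Step 3: property (L).* The sections of $M^e$ contained in $N$ are exactly the $G$-images of $M$ contained in $N$. Indeed, a set of either kind in $M_{i+1}$ misses one of the two duplicated branches. So either it or its image under the swap lies in $M_i$, and induction applies.

Let $C\subset\Gamma$ be a section, $K$ a branch of $M$ at $v$, and $B^*$ a twin of $B_C(K)$ meeting $\Gamma$. It is a branch at $C(v)$. Property (L) for $N$ gives a section $C'\subset N$ that agrees with $C$ outside $K$ and has $C'(K)\subset B$.

Carry $C'$ into $\Gamma$ by elementary folds of $X$. Each acts on the current set as an element of $G$, and fixes $C(M-K)$. A vertex of $\Gamma$ adjacent to all of $C(\partial K)$ is adjacent to all of $\partial B^*$, and hence to all of $\partial B\cap\Gamma$. So by Lemma 2.3, the connected image of $C'(K)$ stays in $B$. The final set is the required section. Thus $\Gamma$ is admissible in $M^e$.

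*Step 4: weights.* Proposition 4.3 gives an isomorphism $X\to M^e$ fixing $\Gamma$. So an $M$-branch $B$ is flat exactly when $B^*$ is, and then the two have the same base, contained in $M$. By Lemma 4.1(a), the same holds with $M_i$ in place of $M$.

Put $w(B\cap M)=m(B)$ for flat $M$-branches $B$, and $w=1$ on the other branches of $M$. We construct $\mu$ on $M_i$ inductively so that flat $M_i$-branches satisfy:

- $m(B)=w(\operatorname{tp}B^*)\,\mu(Q)$, where $Q$ is the base of $B$;
- $B\approx B'$ if and only if $B^*$ and $B'^*$ are twins.

For $i=0$, take $\mu=1$. If $M_{i+1}$ comes from the good swap $(\sigma,\lambda)$, put $\mu(\sigma x)=\mu(x)/\lambda(x)$ for $x\in M_i$. This is consistent because $\lambda=1$ on fixed vertices. The first property follows from (3) and Lemma 4.1(a).

For the second, note that both relations are invariant under the swap. So we may assume that $B$ is an $M_i$-branch. Suppose $B'$ is related to $B$ in either sense. By Lemma 4.1(b), $B'$ either meets $M_i$ or is the new copy, and in the latter case we replace it by the original. By flatness it is now an $M_i$-branch, and induction applies.

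For a flat branch $K$ of $\Gamma$, the second property gives $m(B(K))=n(K)$. So (1) holds, and $\Gamma$ covers $(M,w)$.

*Step 5: uniqueness.* In the same way $\Lambda$ covers $(M',w')$, where $M'\subset X'$ is a reduced retract. The image of $M$ under the given similarity is reduced. Folding it into $M'$ therefore produces a similarity $(\psi,\lambda)$ with $\psi M\subset M'$. By symmetry $|M|=|M'|$, so $\psi$ identifies $M$ with $M'$.

By (3), $w(K)=\lambda(Q)w'(K)$ for each flat branch $K$ of $M$ with base $Q$. Replacing $\mu'(x)$ by $\mu'(x)/\lambda(\operatorname{tp}x)$ shows that $\Lambda$ covers $(M,w)$. ∎

## 7. From covers to quasi-isometries

**Proposition 7.1.** If $\Gamma$ and $\Lambda$ cover $(M,w)$, then $A_\Gamma$ and $A_\Lambda$ are quasi-isometric.

We start with an isomorphism $X\to X'$ and rearrange branches on both sides, in finitely many stages, until it gives a quasi-isometry.

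### 7.1. A generic isomorphism

Let $\alpha:X\to M^e$ and $\beta:X'\to M^e$ be given by Proposition 4.3. Call the preimages of the twin classes of $M^e$ *sorts*. Each sort is a union of twin classes of $X$ or $X'$, and the partition of a family into sorts depends only on types.

Extend the functions $\mu,\mu'$ of (1) to $X,X'$ by type. For $h\in H(M^e)$, put $\varphi=\beta^{-1}h\alpha$ and $\lambda(x)=\mu(x)/\mu'(\varphi x)$. Then $\lambda$ takes finitely many values, and (1) gives:

**(S1)** In a flat family with base $Q$, a sort made of $m$ twin classes is sent to a sort made of $m/\lambda(Q)$ twin classes.

We can choose $h$ so that in addition:

**(S2)** If $O$ and $O'$ are twin classes in corresponding sorts, then $\varphi O\cap O'$ is infinite.

Indeed, fix $O$ and $k$, and consider the condition that all these intersections have at least $k$ members. It is open in the Polish group $H(M^e)$. It is dense, because we can swap twins that miss any given finite set. Now apply Baire's theorem.

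Both properties persist when $\varphi$ is composed with elements of $H(X)$ and $H(X')$. From now on, primes on vertices, subsets and families of $X$ denote images under $\varphi$.

### 7.2. Rearrangements

Let $D$ be the boundary of a family of $\Gamma$. The families $F$ of $X$ with boundary of type $D$ correspond to the hubs of $T_D$. The members of $F$ correspond to certain adjacent blocks. For each such $F$ and each $B\in F$, choose $u_B$ in the group generated by the base, so that $B\mapsto u_BB$ permutes $F$.

*There are $\sigma\in H(X)$ and elements $a_F\in A_\Gamma$ such that $\sigma=a_Fu_B$ on the block of $B$, and $\sigma=a_F$ on the blocks adjacent to $F$ that correspond to no member.*

To see this, choose the $a_F$ moving outward in $T_D$, so that the prescriptions agree on each block. They define an automorphism of $T_D$. They agree on the sets carried by hubs, since $u_B$ fixes $\partial F$. So they define an automorphism of $X$.

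Each $a\in A_\Gamma$ identifies the coordinate line of $x$ with that of $a\cdot x$. The element $u_B$ does not change the coordinates in $\partial F$, so $\sigma$ also induces well-defined identifications of coordinate lines. By Lemma 2.2:

**(R)** If $\operatorname{tp}z\notin D$, then $\sigma$ acts as a single element of $A_\Gamma$ on $\operatorname{st}(z)$, on its coordinate lines, and on all families whose boundary contains $z$.

### 7.3. Domains

A *piece* is a nonempty set $U\cap B$, where $B$ belongs to a splitting family with base $U$. A *domain* is a piece or a nonempty set of the form $S^\perp$. Domains are parabolic and are preserved by $\varphi$. The whole of $X$ is a domain. So is each vertex $x$, since $\{x\}$ is a piece if $x$ is free and equals $\{x\}^{\perp\perp}$ otherwise.

**Lemma 7.2.**

(a) If $U$ is the base of a splitting family $F$, then every domain either contains $U$ or meets at most one member of $F$.

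(b) Nonempty intersections of two domains are domains.

(c) Let $V$ be a domain that is not the base of a splitting family. Then $V$ lies in one component of $X-V^\perp$, and every domain $W\subsetneq V$ has $W^\perp\supsetneq V^\perp$.

*Proof.* (a) If $S^\perp$ meets two members of $F$, then $S\subset\partial F$, so $S^\perp\supset U$. Suppose a piece $U_1\cap B_1$ meets two members. Then $U_1\supsetneq U$, so $\partial B_1\subsetneq\partial F$. Thus $U$ and all members of $F$ lie in one component of $X-\partial B_1$, which must be $B_1$.

(b) By (a), the intersection of a domain $V$ with a piece $U\cap B$ is empty, or $U\cap B$, or $V\cap U$. This reduces the claim to sets of the form $S^\perp$.

(c) If $V$ met two components, then $V^{\perp\perp}$ would be the base of a splitting family, and would equal $V$ by (a). Suppose $W\subsetneq V$ and $W^\perp=V^\perp$. Then $W$ must be a piece $U_1\cap B_1$. Since $\partial B_1\subset V^\perp$, the set $V$ lies in $U_1$ and in one component of $X-\partial B_1$. So $V\subset W$, a contradiction. ∎

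### 7.4. The induction

For a domain $V$, let $R_V$ be the metric quotient of $(A_\Gamma,d_V)$. If $V=gS^e$, then $gA_S$ maps isometrically onto $R_V$. Below, "bounded" means bounded independently of all vertices, domains, branches and group elements involved.

We modify $\varphi$ and construct uniform quasi-isometries $f_V:R_V\to R_{V'}$. We require the following quantities to be bounded whenever $V$ is standard at $g$, and we require the symmetric statements for the coarse inverses.

- **(A)** $d_{V'}(f_V(g),P_{x'})$, for $x\in V\cap g\Gamma$.
- **(B)** $d_{W'}(f_V(g),f_W(g))$, for domains $W\subset V$ standard at $g$.
- **(C)** $\sum_{t\in V-B}|t'(f_V(g))-t'(B')|$, for branches $B$ standard at $g$ with base $V$.

The map $f_X$ then proves Proposition 7.1.

Consider the sets $V^\perp$ for domains $V$, together with the boundaries of families. The *level* of such a set is the length of the longest chain of such sets strictly above it. Levels are at most $|\Gamma|$ and are preserved by $\varphi$. We treat the levels in increasing order, in two steps each.

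1. Construct $f_V$, with (A) and (B), when $V^\perp$ has the current level and $V$ is not the base of a splitting family.
2. For each family whose boundary has the current level, rearrange it to obtain (C). If it is splitting, also construct $f_V$ for its base.

We carry out the rearrangements one type $D$ at a time, on each side, and transport all previous data along them. Let us check that this destroys nothing.

A set of the current or an earlier level either has type exactly $D$ or contains a vertex of type outside $D$. In the second case, (R) shows that the corresponding domain or family is merely translated, together with its coordinates. A domain from Step 1 with $V^\perp$ of type $D$ is carried by one block, by Lemma 7.2(c), so it too is merely translated. Finally, the base of a non-splitting family $F$ being rearranged is translated by $a_F$. We may therefore treat the families of a given level independently.

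**Step 1.** By Lemma 7.2(c), all proper subdomains of $V$ have been treated.

If $V=\{x\}$, put $f_V(n)=\lfloor\lambda(x)n\rfloor$. If $V$ is a join, its irreducible factors are domains, and we let $f_V$ be the product of their maps. Properties (A) and (B) follow factor by factor.

Now suppose that $V$ is not a join, has more than one vertex, and is standard at $g$. Put $V_g=V\cap g\Gamma$. The key estimate is:

**Claim.** The distance $d_{W'}(f_W(g),P_{x'})$ is bounded for $x\in V_g$ and domains $W\subsetneq V$ standard at $g$.

Expand this distance by (2). For $t\in W-\operatorname{st}(x)$, let $B$ be the branch at $t$ containing $x$. By Lemma 2.1(b), either $B$ contains some $s\in W\cap g\Gamma$, or $B$ is standard at $g$.

In the first case $t'(x')=t'(s')$. The sum of all such terms is bounded by (A) for $W$.

In the second case there are boundedly many possibilities for $B$. The set $\partial B$ contains $V^\perp$. The inclusion is strict, since $x$ and $t$ lie in one component of $X-V^\perp$. So the family of $B$ and its base $U\ni t$ have already been treated. The terms belonging to $B$ have bounded sum, by (C) for $B$ and by (B) for $U\cap W$ inside both $U$ and $W$. This proves the claim.

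Let $x,y\in V_g$ be distinct. By Lemma 7.2(c) and the description of $T_D$, they are joined by a path in $g\Gamma-V^\perp$. If $t\in V$ and $t'(x')\ne t'(y')$, then $\operatorname{st}(t)$ meets this path. So $t$ lies in one of the proper subdomains $V\cap\operatorname{lk}(z)$, with $z$ on the path. By (2) and the claim, $d_{V'}(P_{x'},P_{y'})$ is bounded.

The images of the $P_{x'}$ in $R_{V'}$ are convex, and so are their cubical neighbourhoods. By Helly's property for CAT(0) cube complexes, some point is boundedly close to all of them. Define $f_V(g)$ to be such a point. This gives (A).

Every $t\in V$ fails to commute with some $x\in V_g$. So (2) gives, for $W\subset V$ and any points $p,q$,
$$d_{W'}(p,q)\le\sum_{x\in V_g}\big(d_{W'}(p,P_{x'})+d_{W'}(q,P_{x'})\big).\tag{4}$$
Together with (A) and the claim, this gives (B).

Let $g,h$ be joined by an edge of direction $x\in V$. We compare $f_V(g)$ with $f_V(h)$. The coordinates in $V'-\operatorname{st}(x')$ contribute a bounded total, by (A). The others contribute a bounded total by (B), applied to $\{x\}$ and to $V\cap\operatorname{lk}(x)$. So $f_V$ is coarsely Lipschitz.

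Construct $\bar f_V$ symmetrically. By (A) for both maps, $\bar f_Vf_V(g)$ is boundedly close to every $P_x$ with $x\in V_g$. By the analogue of (4) in $X$, it is boundedly close to $g$. The same holds for the other composite. So $f_V$ is a uniform quasi-isometry.

**Step 2 for a non-splitting family $F$.** The map $f_V$ for its base $V$ has already been constructed. The position $(t(B))_{t\in V}$ identifies each twin class of $F$ with $R_V$. So a sort and its image have the forms $R_V\times\{1,\dots,m\}$ and $R_{V'}\times\{1,\dots,m'\}$. There is a bijection $b$ between them at bounded distance from $f_V$, for the following reasons.

- If $V$ is not a clique, both spaces are non-amenable. Taking $r$-neighbourhoods then multiplies the size of every finite set by a factor tending to infinity with $r$. Hall's marriage theorem gives $b$, with a uniform bound. This is Whyte's argument [W].
- If $V$ is a clique, regard the two sets as lattices of covolumes $1/m$ and $1/m'$. The map $f_V$ is close to an affine map of determinant $\lambda(V)$, which equals $m/m'$ by (S1). In suitable lattice bases, its linear part has determinant one and is a product of elementary shears. Each shear is at bounded distance from a bijection of the lattice (compare [DO]). Only finitely many linear parts occur, so the bound is uniform.

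By permuting the labels over each position on both sides, we may assume that $b$ also satisfies (S2). Then $b=\pi'\varphi\pi^{-1}$, for permutations $\pi$ of $F$ and $\pi'$ of $F'$ that preserve twin classes. Rearranging by $\pi$ and $\pi'$ gives (C).

**Step 2 for a splitting family $F$.** Let $V$ be its base. After a translation, $R_V=A_U$ is the free product of the groups $A_{U\cap K}$, over the types $K$ in $F$. To the branch $uB(K)$ associate the *slot* $uA_{U\cap K}$, labelled by $K$.

Each slot is a point or is infinite, and at least two types have infinite slots. A branch $B\in F$ is standard at $g$ exactly when its slot contains $g$. On its slot, each coordinate $t\in V-B$ equals $t(B)$. If the slot is infinite, we already have a uniform quasi-isometry $f_{V\cap B}$ from it to the slot of $B'$.

Fix base points in $R_V$ and $R_{V'}$. The *entry point* of a slot is its point nearest the base point. Each point other than the base point is a non-entry point of exactly one slot. The other slots through that point are *children* of this slot, and at least one of them is infinite.

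Call a pair of types *allowed* if they lie in corresponding sorts. We construct a new matching of the slots, using allowed pairs.

A *task* is a pair of sets of unmatched slots, one on each side. Each set must contain an infinite slot, have at most $N$ members, and have entry points of diameter at most $N$. The constant $N$ is fixed below. The first task consists of the slots through the base points. We perform a task in three stages.

*(i) Enlarge and match.* Enlarge both sets by successively adding children, until they can be matched with each allowed pair of types occurring exactly $N+1$ times. Use only children attached at even distance from their parent's entry point. This is possible within a bounded distance, because children of every type are available once we have added one infinite child of an infinite slot. Match the enlarged sets.

*(ii) Assign branches.* Use a fixed enumeration of $F$. To each matched pair $(P,P^\dagger)$, assign the first unused $B\in F$ such that $(B,B')$ has the same pair of types. It exists by (S2). Choose $u_B$ and $u_{B'}$ carrying the slots of $B$ and $B'$ to $P$ and $P^\dagger$. This gives a uniform quasi-isometry $f_P:P\to P^\dagger$. Using the stabilizers of the slots, we arrange that it preserves entry points.

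*(iii) Create new tasks.* If $P$ is infinite, partition $P$ and $P^\dagger$ into the Voronoi cells of a sufficiently separated net and of its image under $f_P$. The cells have bounded diameter, each contains a point at odd distance from the entry point, and $f_P$ sends each cell boundedly close to its mate. The unmatched children attached to two corresponding cells form a new task. The bounds in this stage do not depend on $N$, and we choose $N$ larger than all of them.

Order the tasks so that each is eventually performed. By induction on depth, every slot is matched. Every allowed pair occurs infinitely often, so every $B\in F$ is used. Thus the elements $u_B$ and $u_{B'}$ define rearrangements.

Let $P_1$ be a child of $P$, with entry point $g$. Then $f_P(g)$ and $f_{P_1}(g)$ are boundedly close. This follows from (i) if the two slots were matched in the same task, and from (iii) otherwise. The slots through the base point were matched in a single task.

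So the maps $f_P$ combine, up to bounded error, into one map $f_V$. Every edge of $R_V$ lies in a slot, so $f_V$ is coarsely Lipschitz. The inverse maps combine in the same way. Hence $f_V$ is a uniform quasi-isometry.

Property (C) holds by construction. By Lemma 7.2(a), every proper subdomain of $V$ lies in a piece. So (A) and (B) follow from the same properties for the pieces.

This completes the induction and proves Proposition 7.1. ∎

Propositions 5.1, 6.1 and 7.1 prove part 2 of the Main Theorem. They also show that, for normal graphs, $A_\Gamma$ and $A_\Lambda$ are quasi-isometric exactly when there is a similarity $\Gamma^e\to\Lambda^e$.

## 8. The algorithm

Normalize both graphs as in Section 3. If the groups are quasi-isometric, Section 6 provides a common weighted graph with $|M|\le|\Gamma|$. Moreover, each of $\Gamma$ and $\Lambda$ lies in a subgraph of $M^e$ obtained from $M$ by at most $\max(|\Gamma|,|\Lambda|)$ duplications. The translation swaps used for these duplications may be chosen by any fixed rule. This leaves a computable finite list of candidates for $M$ and the two embeddings.

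The proof of Lemma 2.1 computes the branch at $t$ containing a given vertex, in the form $gB(K)$. Equality of branches, the twin relation, and membership in a boundary or a base all reduce to membership in standard subgroups of $A_M$, which is decidable. So we can decide whether a candidate is admissible, and compute the integers $n(K)$.

For each admissible candidate, take logarithms in the equations (1) for both graphs. This gives a finite linear system in $\log w$, $\log\mu$ and $\log\mu'$. Its coefficients are integers, and its right-hand sides are logarithms of positive integers $n_j$. Compute an integer basis of the linear relations among the left-hand sides. The system is solvable exactly when $\prod_jn_j^{k_j}=1$ for each basis vector $(k_j)$. This is a finite computation with integers, which proves part 3. ∎
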